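\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}

\title[Optimal damping of dispersive estimates]{Optimal damping of dispersive estimates for higher-order Schr\"odinger equations and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Schr\"odinger equations with an arbitrary smooth symbol in dimension $d\ge2$, and determine which powers of the Hessian determinant restore the decay rate $|t|^{-d/2}$. The critical power is $\max\{1,\frac d2-1\}$. The same power is critical for the $L^2$ bound of oscillatory integral operators with an arbitrary smooth phase. This gives the optimal order in the damping theorems of Sogge and Stein. For polynomial symbols and $d\ne4$, the critical power is attained, uniformly over bounded sets of coefficients. The fourth-order approximation of the pseudo-relativistic equation is extremal in every dimension. As an application, we prove damped Strichartz estimates for all smooth symbols.
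\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
We study the linear equation
\begin{equation}\tag{LS}\label{LS}
i\partial_tu=P(D)u,
\end{equation}
where $u:\R\times\R^d\to\mathbb C$, $d\ge2$, and $P$ is a real smooth symbol. The motivating examples are the higher-order Schr\"odinger equations of \cite{CLM}. Their symbols $\Omega_J^{(c)}$ are the Taylor polynomials of degree $2J$ of $\sqrt{c^4+c^2|\xi|^2}-c^2$. For odd $J$, Hong, Kwak and Yang \cite{HKY} bounded the Hessian determinant from below, and deduced the decay rate $|t|^{-d/2}$ and Strichartz estimates uniformly in $c$. For even $J$, the determinant vanishes on two spheres, and they obtained weaker estimates. Both arguments use the explicit form of the symbol. It is natural to ask what the size of the Hessian determinant alone implies for a general symbol.

The classical way to pose this question is to damp the degenerate frequencies. For $\psi\in C_c^\infty(\R^d)$ and $\re z>0$, set
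$$\boxed{\quad \mathcal I_z(t,x)=\int_{\R^d}e^{i(x\cdot\xi-tP(\xi))}\,|\det D^2P(\xi)|^z\,\psi(\xi)\,d\xi.\quad}$$
One asks for which $z$ the estimate
\begin{equation}\label{decay}
\sup_x|\mathcal I_z(t,x)|\le C|t|^{-d/2}
\end{equation}
holds. Stationary phase suggests $z=\frac12$, and this is correct for polynomials in one variable \cite{K}. Sogge and Stein \cite{SS1} proved \eqref{decay} for all smooth $P$ with $z=2d$. For convex symbols of finite type, Cowling and Mauceri \cite{CM} lowered the order to $\frac{d+3}2$. Cowling, Disney, Mauceri and M\"uller \cite{CDMM} showed that $z=\frac12$ fails for $d\geq5$, even for convex analytic symbols. Gressman \cite{Gr} found an obstruction already in two dimensions. Recently, Lee and Oh \cite{LO} proved \eqref{decay} with $z=\frac12$ for convex analytic symbols of finite type when $d=2,3$. They point out that the damping order needed in general is not understood. For a related estimate with a lower bound on the determinant, we refer to \cite{ABZ}.

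The problem has a more general form. Given a real smooth phase $\Phi$ on $\R^d\times\R^d$ and $\psi\in C_c^\infty(\R^{2d})$, let
$$T_{\lambda,z}f(x)=\int_{\R^d}e^{i\lambda\Phi(x,y)}|h(x,y)|^z\psi(x,y)f(y)\,dy,\qquad h=\det\nabla_x\nabla_y\Phi .$$
Here the question is when $\|T_{\lambda,z}\|_{L^2\to L^2}\le C\lambda^{-d/2}$. The choice $\Phi(x,y)=-P(x-y)$ leads back to \eqref{decay}. Sogge and Stein \cite{SS2} showed that a sufficiently large multiple of $d$ works for every phase. Phong and Stein \cite{PS} proved that $\re z=\frac12$ suffices for analytic phases when $d=1$. For singularities of finite type and further results, see \cite{Co} and the survey \cite{GS}.

\subsection{Damped dispersive estimates}
We show that in both problems the critical order is
$$\boxed{\quad z_d=\max\Big\{1,\ \frac d2-1\Big\}.\quad}$$
For $\lambda\ge1$, let $N_z(\lambda)$ denote either $\sup_x|\mathcal I_z(\pm\lambda,x)|$ or $\|T_{\lambda,z}\|_{L^2\to L^2}$. By the phase we mean $P$ or $\Phi$, respectively.

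\begin{theorem}[Damped estimates: upper bounds]\label{Thm:upper}
Let $d\ge2$.
\begin{enumerate}
\item If the phase is smooth, $\re z>1$ and $\epsilon>0$, then
\begin{equation}\label{main}
N_z(\lambda)\le C(1+|z|)^{4d}\big(\lambda^{-\frac d2}+\lambda^{-1-\re z+\epsilon}\big).
\end{equation}
In particular, the decay rate is $\lambda^{-d/2}$ whenever $\re z>z_d$.
\item If the phase is real-analytic near $\operatorname{supp}\psi$ and $\re z\ge1$, then \eqref{main} holds with $\epsilon=0$, unless $(d,\re z)=(4,1)$. In that case it holds with an additional factor $\log^2(2\lambda)$.
\item If the damping factor is replaced by the $k$-th power of the signed determinant, then the bound $C\lambda^{-d/2}$ holds in every dimension. Here $k\ge2$ is an integer, and $k=1$ is also allowed for real-analytic phases.
\end{enumerate}
For smooth phases, $C$ depends on the phase and on $\psi$ only through the support of $\psi$ and bounds for finitely many derivatives. For polynomial phases, the same is true in \textup{(2)} and \textup{(3)}, with a further dependence on the degree.
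\end{theorem}

\begin{remark}
\begin{enumerate}
\item No convexity, finite type or rank condition is assumed.
\item Let $\Sigma\subset\R^{d+1}$ be a smooth hypersurface with Gaussian curvature $K$, and let $d\sigma$ be a smooth compactly supported measure on it. Then $|\widehat{|K|^zd\sigma}(\zeta)|\le C|\zeta|^{-d/2}$ for $\re z>z_d$. Indeed, $\Sigma$ is locally a graph in each of $d+1$ linearly independent directions $e$, and $|\zeta\cdot e|\gs|\zeta|$ for one of them. In each graph, $K$ is a smooth nonvanishing multiple of the Hessian determinant. Thus $z_d$ replaces the order $2d$ of \cite{SS1}.
\end{enumerate}
\end{remark}

The second main result shows that a single equation accounts for both terms in $z_d$.

\begin{theorem}[Damped estimates: lower bounds]\label{Thm:lower}
Let $P=\Omega_2^{(1)}=\frac12|\xi|^2-\frac18|\xi|^4$ and $\re z>0$. There are $\psi_1,\psi_2\in C_c^\infty(\R^d)$ and $a>0$ such that, for large $t$,
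\begin{align*}
|\mathcal I_z(t,0)|&\ge a\,t^{-\frac{(d-1)\re z+1}2}&&\text{if }\psi=\psi_1,\\
|\mathcal I_z(t,0)|&\ge a\,t^{-1-\re z}&&\text{if }\psi=\psi_2\text{ and }z\notin2\Z .
\end{align*}
The same lower bounds hold for $\|T_{t,z}\|_{L^2\to L^2}$ with $\Phi=-P(x-y)$ and suitable cutoffs.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Leave aside the case $(d,\re z)=(4,1)$. Then the decay rate $\lambda^{-d/2}$ holds for all polynomial phases if and only if $\re z\ge z_d$ or $z$ is a positive even integer. For $\re z\ge1$ and $z\notin2\Z$, the worst decay exponent among analytic phases is exactly $\min\{\frac d2,1+\re z\}$.
\item The two cutoffs localize to the two degenerate spheres described in \cite[Section 4]{HKY}. The mechanisms are not new: they go back to the counterexamples of \cite{Gr} and \cite{CDMM}, respectively. The point is that no smooth phase is worse.
\item We do not know whether the logarithm is needed when $d=4$. We also do not treat $\re z=z_d$ for phases that are merely smooth.
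\end{enumerate}
\end{remark}

The proof of Theorem \ref{Thm:upper} uses wave packets \cite{CF} and Schur's test. Decompositions according to the size of $h$ are standard in this subject \cite{SS2,Co,GS}. Here the packets are adapted instead to the scales on which $|h|^z$ is actually smooth, separately in $x$ and in $y$. If such a scale is small, then either a minor of order $d-2$ is large compared with $h$, or the region is a thin shell around $\{h=0\}$. Both alternatives give the same gain in a level set estimate (Lemma \ref{Lem:shell}), and this gain produces the number $z_d$.

\subsection{Applications}
We call $(q,r)$ \textit{admissible} if $2<q<\infty$ and $\frac2q+\frac dr=\frac d2$.

\subsubsection{Strichartz estimates for general symbols}
For space-time estimates, the obstruction responsible for the order $\frac d2-1$ can be avoided.

\begin{theorem}[Damped Strichartz estimates]\label{Thm:Strichartz}
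Let $P$ be smooth, $\psi\in C_c^\infty(\R^d)$, $(q,r)$ admissible and $\theta>\frac2{dq}$. Then
$$\big\|(|\det D^2P|^\theta\psi)(D)\,e^{-itP(D)}f\big\|_{L_t^q(\R;L_x^r(\R^d))}\le C\|f\|_{L^2(\R^d)}.$$
The constant depends on $P$ and $\psi$ only through the support of $\psi$ and bounds for finitely many derivatives.
\end{theorem}

\begin{remark}
This exponent is not claimed to be optimal. The symbols $\delta|\xi|^2$, $\delta\to0$, show that $\theta\ge\frac1{dq}$ is necessary, so we are within a factor two. For $q=r$, the exponent $\frac1{dq}$ corresponds to the affine Stein--Tomas conjecture, which we do not prove. It is known up to the endpoint for $d=2$ \cite{Li}, and for convex analytic symbols of finite type when $d\le3$ \cite{LO}.
\end{remark}

\subsubsection{Higher-order equations without frequency cutoff}
Let $P$ be a real polynomial of degree at most $n$, where $n\ge3$. Suppose that its coefficients of degree at least two have modulus at most $A$, and set
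$$\mathcal D(\xi)=\frac{|\det D^2P(\xi)|}{(A\la\xi\ra^{n-2})^d}.$$

\begin{theorem}[Uniform estimates for \eqref{LS}]\label{Thm:poly}
Let $z\ge z_d$, with $z>1$ if $d=4$. Let $(q,r)$ be admissible and $\theta>\frac2{dq}$. Then
\begin{align*}
\|\mathcal D(D)^ze^{-itP(D)}f\|_{L^\infty}&\le C(A|t|)^{-\frac d2}\|f\|_{L^1},\\
\|\mathcal D(D)^\theta e^{-itP(D)}f\|_{L^q_t(\R;L^r_x)}&\le CA^{-\frac1q}\|f\|_{L^2},
\end{align*}
where $C$ depends only on $d,n,z,q$ and $\theta$.
\end{theorem}

\begin{remark}
Both estimates are invariant under $P\mapsto c^2P(\cdot/c)$, $\mathcal D\mapsto\mathcal D(\cdot/c)$. Hence they apply to $\Omega_J^{(c)}$ uniformly in $c$, for odd and even $J\ge2$ alike.
\end{remark}

\subsection{Organization}
Section 2 contains the wave packet estimate and the basic level set bounds. Theorems \ref{Thm:upper} and \ref{Thm:lower} are proved in Sections 3 and 4. The two applications are given in Sections 5 and 6.

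\section{Preliminaries}

\subsection{Notations}
\begin{itemize}
\item $B\subset\R^{2d}$ is a fixed ball containing the supports of all amplitudes. In the analytic case we assume, after a partition of unity, that $\Phi$ is analytic near $\overline B$.
\item $\nu$ is a fixed number. We take $\nu>0$ in the smooth case and $\nu=0$ in the analytic case.
\item Implicit constants are independent of $\lambda$ and of all scale parameters. They may depend on $\nu$, $\re z$ and the data listed in Theorem \ref{Thm:upper}.
\item $s_1\ge\dots\ge s_d$ are the singular values of $\nabla_x\nabla_y\Phi$. We write $m_j=s_1\cdots s_j$ and $m_0=1$. Thus $m_d=|h|$ and $m_j\ls m_{j-1}$.
\item $M_j$ is the vector of all $j\times j$ minors of $\nabla_x\nabla_y\Phi$, with $M_0=1$. By the Cauchy--Binet formula, $|M_j|\sim m_j$.
\item For $g>0$, we set $\bar g=\min\{g,1\}$ and $\Lambda_g=\prod_{i=1}^d(s_i^2+g^2)^{1/2}\sim\sum_{j=0}^dm_jg^{d-j}$.
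\item For an amplitude $a$, let $T[a]f(x)=\int e^{i\lambda\Phi(x,y)}a(x,y)f(y)\,dy$.
\item For a weight $W\ge0$ on $B$, extended by zero, we define
\begin{align*}
I_1(W,g)&=\sup_{y,p}\int_{\{x:\,|\nabla_y\Phi(x,y)-p|\le g\}}W(x,y)\,dx,\\
I_2(W,g)&=\sup_{x,p}\int_{\{y:\,|\nabla_x\Phi(x,y)-p|\le g\}}W(x,y)\,dy.
\end{align*}
\end{itemize}
A derivative of order $k$ of a determinant is a sum of determinants in which at most $k$ rows are differentiated. Expanding along these rows, we get
\begin{equation}\label{minors}
|\partial^\gamma M_j|\ls m_{(j-|\gamma|)_+}\quad\text{on }B.
\end{equation}

\subsection{Wave packet estimate}

\begin{lemma}\label{Lem:Schur}
Let $\lambda\ge1$ and $0<w_1,w_2\le\lambda^{-1/2}$. Suppose that $a\in C_c^\infty(B)$ satisfies
$$|\partial_x^\alpha\partial_y^\beta a|\le W\,w_1^{-|\alpha|}w_2^{-|\beta|}\quad\text{for }|\alpha|,|\beta|\le2d.$$
Then
$$\|T[a]\|_{L^2\to L^2}^2\ls I_1\Big(W,\frac1{\lambda w_2}\Big)\,I_2\Big(W,\frac1{\lambda w_1}\Big).$$
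\end{lemma}

\begin{proof}
Fix a smooth $\varphi$ supported in the unit ball with $\|\varphi\|_2=1$, and let
$$\varphi^w_{x,\xi}(x')=w^{-d/2}\varphi\big(\tfrac{x'-x}w\big)e^{ix'\cdot\xi}.$$
The map $f\mapsto(2\pi)^{-d/2}\la f,\varphi^w_{x,\xi}\ra$ is an isometry of $L^2(\R^d)$ into $L^2(\R^{2d})$. Hence it suffices to bound the operator with kernel
$$\mathcal K(x,\xi;y,\eta)=\la T[a]\varphi^{w_2}_{y,\eta},\varphi^{w_1}_{x,\xi}\ra .$$
This is an integral over the box $Q=\{|x'-x|\le w_1,\ |y'-y|\le w_2\}$, and we may assume that $Q$ meets $B$.

Write $\lambda\Phi$ as its first-order Taylor polynomial at $(x,y)$ plus a remainder $R$. On $Q$, we have $|\partial^\gamma R|\ls\lambda^{|\gamma|/2}$ for $|\gamma|\ge1$. Since $\lambda^{1/2}\le w_i^{-1}$, the factor $e^{iR}$ can be absorbed in the amplitude. Also, $\lambda\nabla\Phi$ varies by $O(\lambda^{1/2})$ on $Q$. Integration by parts with $(1-w_1^2\Delta_{x'})^d(1-w_2^2\Delta_{y'})^d$ therefore gives
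$$|\mathcal K|\ls(w_1w_2)^{-\frac d2}\iint_Q\frac{W(x',y')\,dx'dy'}{\la w_1(\lambda\nabla_x\Phi(x',y')-\xi)\ra^{2d}\,\la w_2(\lambda\nabla_y\Phi(x',y')+\eta)\ra^{2d}}.$$
We integrate in $(x,\xi)$, and cover the range of $\nabla_y\Phi$ by a lattice of balls of radius $(\lambda w_2)^{-1}$. This yields
$$\iint|\mathcal K|\,dxd\xi\ls\Big(\frac{w_2}{w_1}\Big)^{\frac d2}I_1\Big(W,\frac1{\lambda w_2}\Big).$$
The integral in $(y,\eta)$ satisfies the symmetric bound, and Schur's test completes the proof.
\end{proof}

The next lemma reduces the scalar integrals to operators.

\begin{lemma}\label{Lem:transfer}
Let $b$ be a bounded function supported in a fixed ball. Let $\varphi_0\in C_c^\infty(\R^d)$ satisfy $\sum_{k\in\Z^d}\varphi_0(\cdot-k)=1$. If $\Phi(x,y)=\mp P(x-y)$, then
$$\sup_x\Big|\int e^{i(x\cdot\xi\mp\lambda P(\xi))}b(\xi)\,d\xi\Big|\ls\|T[b(x-y)\varphi_0(y)]\|_{L^2\to L^2}.$$
\end{lemma}

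\begin{proof}
The left-hand side is the $L^2$ operator norm of convolution with $e^{\mp i\lambda P}b$. This convolution is the sum of the integer translates of the operator on the right. Their inputs, and also their outputs, are supported in sets of bounded overlap.
\end{proof}

For this phase, $s_1,\dots,s_d$ are the singular values of $D^2P(x-y)$. So it is enough to prove Theorem \ref{Thm:upper} for operators.

\subsection{Level sets of the gradient}
We count preimages by Taylor approximation and B\'ezout's theorem, an idea due to Yomdin \cite{Y}.

\begin{lemma}\label{Lem:count}
Let $G:\R^d\to\R^d$ be smooth and $\nu>0$. Let $Z$ be the set of nondegenerate zeros of $G$ in a fixed ball. Then
\begin{equation}\label{count}
\sum_{x\in Z}|\det DG(x)|^\nu\le C,
\end{equation}
where $C$ depends only on $d$, $\nu$, the ball, and bounds for finitely many derivatives of $G$ near it.
\end{lemma}

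\begin{proof}
Let $Z_\delta=\{x\in Z:|\det DG(x)|\ge\delta\}$. By dyadic summation, it suffices to show that $\#Z_\delta\ls\delta^{-\epsilon}$ for each $0<\epsilon\le1$ and all small $\delta$.

For $x\in Z_\delta$, we have $\|DG(x)^{-1}\|\ls\delta^{-1}$. Apply the contraction principle to $x'\mapsto x'-DG(x)^{-1}\widetilde G(x')$. It gives $c_1,c_2>0$ with the following property: if $\|\widetilde G-G\|_{C^1(B(x,c_1\delta))}\le c_2\delta^2$, then $\widetilde G$ has exactly one zero in $B(x,c_1\delta)$, and this zero is nondegenerate. Taking $\widetilde G=G$, we see that $Z_\delta$ is $c_1\delta$-separated.

Cover $Z_\delta$ by $O(\delta^{-\epsilon})$ balls of radius $\delta^{\epsilon/d}$. On the double of each ball, let $\widetilde G$ be the Taylor polynomial of $G$ of degree $L=\lceil3d/\epsilon\rceil$. Its error in $C^1$ is $O(\delta^3)$. Thus each point of $Z_\delta$ in the ball lies within $c_1\delta$ of a nondegenerate zero of $\widetilde G$. By B\'ezout's theorem there are at most $L^d$ such zeros. By separation, each of them is close to $O(1)$ points of $Z_\delta$.
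\end{proof}

If $G$ is a polynomial map, \eqref{count} holds with $\nu=0$ by B\'ezout's theorem. If $\Phi$ is analytic, the maps $G$ used below depend analytically on parameters in a compact set. Then \eqref{count} again holds with $\nu=0$, because the fibers of a relatively compact subanalytic family have a bounded number of connected components \cite[Theorem 3.14]{BM}.

\begin{lemma}\label{Lem:level}
For $i=1,2$, $0\le j\le d$ and $g>0$,
\begin{equation}\label{level}
I_i(m_j^{1+\nu},g)\ls\bar g^{\,j}.
\end{equation}
Consequently, for $0<g\le1$,
\begin{equation}\label{levelL}
I_i(\Lambda_g^{1+\nu},g)\ls g^d.
\end{equation}
\end{lemma}

\begin{proof}
By symmetry we take $i=1$, and we fix $y$. Up to sign, each $j\times j$ minor is the Jacobian of a map $F$ whose components are $j$ of the functions $\partial_{y_k}\Phi(\cdot,y)$ and $d-j$ of the coordinates $x_l$. This map sends the domain of integration into a set of measure $O(\bar g^{\,j})$. The area formula and \eqref{count}, applied to $F$ minus a constant, give \eqref{level}. Then \eqref{levelL} follows from $\Lambda_g\sim\sum_jm_jg^{d-j}$.
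\end{proof}

\section{Damped estimates: Upper bounds}

\subsection{Smoothness scales of the damping factor}
On $B\cap\{h\ne0\}$, we define positive smooth functions $\rho,r_1,r_2$ by
$$\rho^2=\frac{|h|}{|M_{d-2}|},\qquad\frac1{r_1^2}=\frac1{\rho^2}+\frac{|\nabla_xh|^2}{h^2},\qquad\frac1{r_2^2}=\frac1{\rho^2}+\frac{|\nabla_yh|^2}{h^2}.$$
We write $F\in S(V)$ if $|\partial_x^\alpha\partial_y^\beta F|\ls Vr_1^{-|\alpha|}r_2^{-|\beta|}$ for all the multi-indices that occur.

\begin{lemma}\label{Lem:symbol}
For $i=1,2$, we have $r_i\le\rho\ls1$ and
\begin{equation}\label{sizes}
\rho^d\ls|h|\ls m_{d-1}r_i\ls r_i,
\end{equation}
\begin{equation}\label{hder}
|\partial^\gamma h|\ls|h|\rho^{-|\gamma|}\quad\text{for }|\gamma|\ge2.
\end{equation}
Moreover, $h\in S(|h|)$ and $r_i\in S(r_i)$.
\end{lemma}

\begin{proof}
Since $\rho^2\sim s_{d-1}s_d$, we have $s_d\ls\rho\ls s_j$ for $j\le d-1$. In particular $\rho\ls1$ and $|h|\gs\rho^d$. By \eqref{minors}, $|\nabla h|\ls m_{d-1}$. Hence $r_i^{-1}\ls s_d^{-1}+m_{d-1}/|h|=2m_{d-1}/|h|$, which proves \eqref{sizes}.

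For $2\le k\le d$, we have $|h|/m_{d-k}=s_{d-k+1}\cdots s_d\gs\rho^k$. Together with \eqref{minors} and $\rho\ls1$, this gives \eqref{hder}. In the same way, $|\partial^\gamma M_{d-2}|\ls|M_{d-2}|\rho^{-|\gamma|}$ for all $\gamma$.

By definition, $|\nabla_xh|\le|h|/r_1$ and $|\nabla_yh|\le|h|/r_2$. Combining these bounds, we obtain
$$h\in S(|h|),\quad|M_{d-2}|\in S(|M_{d-2}|),\quad\nabla_xh\in S(|h|/r_1),\quad\nabla_yh\in S(|h|/r_2).$$
The product and chain rules now give $r_i^{-2}\in S(r_i^{-2})$, and so $r_i\in S(r_i)$.
\end{proof}

\subsection{Level sets near the degenerate set}
The following lemma is the main step. It shows that a small smoothness scale forces a gain in measure.

\begin{lemma}\label{Lem:shell}
Let $0<w\le2$, $g>0$ and $W_i=|h|^{1+\nu}\mathbf 1_{\{r_i\le w\}}$. Then, for $i,k\in\{1,2\}$,
\begin{align}
I_k(W_i,g)&\ls w\,\bar g^{\,d-1},\label{gain1}\\
I_i(W_i,g)&\ls w^2\,\bar g^{\,d-2}.\label{gain2}
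\end{align}
\end{lemma}

\begin{proof}
By \eqref{sizes}, $W_i\ls w\,m_{d-1}^{1+\nu}$. So \eqref{gain1} follows from \eqref{level}.

For \eqref{gain2}, we take $i=1$ and fix $y$ and $p$. Let $C_0$ be a large constant. Where $\rho\le C_0r_1$, we have $|h|=|M_{d-2}|\rho^2\ls w^2m_{d-2}$ on $\{r_1\le w\}$. There $W_1\ls w^2m_{d-2}^{1+\nu}$, and \eqref{level} applies again.

It remains to consider the set
$$E=\{x:\ (x,y)\in B,\ r_1\le w,\ \rho>C_0r_1,\ |\nabla_y\Phi-p|\le g\}.$$
On $E$, we have $|\nabla_xh|\sim|h|/r_1$. Splitting $E$ into $d$ parts, we may assume that $|\partial_{x_j}h|\sim|h|/r_1$ for a fixed $j$. Set $\tau=h/\partial_{x_j}h$. By \eqref{hder},
$$|\tau|\ls w,\qquad\partial_{x_j}\tau=1-\frac{h\,\partial_{x_j}^2h}{(\partial_{x_j}h)^2}=1+O\Big(\frac{r_1^2}{\rho^2}\Big)\ge\frac12\quad\text{on }E.$$

We next choose coordinates that include $\tau$. At a point of $E$, select $d-1$ of the vectors $\nabla_x\partial_{y_k}\Phi$, say $v_1,\dots,v_{d-1}$, with $|v_1\wedge\dots\wedge v_{d-1}|\gs m_{d-1}$. Let $e=\nabla_x\tau/|\nabla_x\tau|$, and write $v_k=a_ke+v_k'$ with $v_k'\perp e$. Expanding the wedge product and using $|v_k|\ls1$, we find
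$$m_{d-1}\ls\max_k\Big|\bigwedge_{l\ne k}v_l'\Big|=\max_k\Big|e\wedge\bigwedge_{l\ne k}v_l\Big|.$$
Hence, after a further finite splitting of $E$, there is a map
$$F=\big(\tau,\ \partial_{y_{k_1}}\Phi,\ \dots,\ \partial_{y_{k_{d-2}}}\Phi,\ x_l\big)$$
with $|\det DF|\gs m_{d-1}$ on $E$. By \eqref{sizes}, $|h|\ls w|\det DF|$ on $E$. Also $|F(E)|\ls w\,\bar g^{\,d-2}$. The area formula gives
$$\int_E|h|^{1+\nu}dx\ls w\int_{F(E)}\ \sum_{x\in E,\ F(x)=b}|h(x,y)|^\nu\,db.$$

To finish, we show that the sum is bounded. The points in it are zeros of
$$G=\big(h-b_1\partial_{x_j}h,\ F_2-b_2,\ \dots,\ F_d-b_d\big).$$
The derivatives of $G$ are bounded uniformly in $y$ and $b\in F(E)$. At these points,
$$|\det DG|=|\partial_{x_j}h|\,|\det DF|\gs h^2.$$
So the sum is $O(1)$ by \eqref{count}, with $\nu/2$ in place of $\nu$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:upper}}
Set $\mu=\lambda^{-1/2}$. We first prove (1) and (2). In the smooth case, choose $0<\nu<\min\{\epsilon,\re z-1\}$. Define
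$$\kappa=\re z-1-\nu\ge0.$$

Let $\chi_0$ be smooth, equal to $0$ on $(0,\frac12]$ and to $1$ on $[1,\infty)$. Put $\chi(s)=\chi_0(s)-\chi_0(s/2)$. For $w\in\{2^{-j}\mu:j\ge0\}$, define $\chi^w(s)=\chi_0(s/\mu)$ if $w=\mu$, and $\chi^w(s)=\chi(s/w)$ otherwise. Then $\sum_w\chi^w=1$ on $(0,\infty)$. We decompose
$$T_{\lambda,z}=\sum_{w_1,w_2}T[a_{w_1,w_2}],\qquad a_{w_1,w_2}=|h|^z\psi\,\chi^{w_1}(r_1)\chi^{w_2}(r_2).$$
The series converges in the Hilbert--Schmidt norm by dominated convergence.

On the support of $a_{w_1,w_2}$, we have $r_i\ge w_i/2$. If $w_i<\mu$, we also have $r_i\le2w_i$. By \eqref{sizes}, each amplitude vanishes near $\{h=0\}$ and is therefore smooth. By Lemma \ref{Lem:symbol}, the hypothesis of Lemma \ref{Lem:Schur} holds with
$$W=C(1+|z|)^{4d}|h|^{1+\nu}|h|^\kappa\,\mathbf 1_{\operatorname{supp}a_{w_1,w_2}}.$$
We suppress the factor $(1+|z|)^{4d}$ from now on. Note that $|h|^\kappa\ls1$, and that $|h|^\kappa\ls w_i^\kappa$ on the support if $w_i<\mu$. Let
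$$g_i=\frac{\mu^2}{w_i},\qquad\Omega(w)=\min\Big\{\frac{\mu^2}w,1\Big\}^{d-2}w^{2+\kappa}.$$

\textit{Case 1: $w_1=w_2=\mu$.} By \eqref{level} with $j=d$, we have $\|T[a_{w_1,w_2}]\|^2\ls\mu^{2d}$.

\textit{Case 2: $w_1,w_2<\mu$.} We use \eqref{gain2} in both factors and obtain
$$\|T[a_{w_1,w_2}]\|^2\ls w_1^{2+\kappa}\bar g_2^{\,d-2}\cdot w_2^{2+\kappa}\bar g_1^{\,d-2}=\Omega(w_1)\Omega(w_2).$$

\textit{Case 3: $w_1<w_2=\mu$.} Here $g_2=\mu$. We use \eqref{gain2} for $I_1$ and \eqref{gain1} for $I_2$. Since $w_1\bar g_1\le\mu^2$,
$$\|T[a_{w_1,w_2}]\|^2\ls w_1^{2+\kappa}\mu^{d-2}\cdot w_1\bar g_1^{\,d-1}\le\mu^d\,\Omega(w_1).$$
The case $w_2<w_1=\mu$ is symmetric.

Collecting the three cases, we arrive at
\begin{equation}\label{collect}
\|T_{\lambda,z}\|\ls\Big(\mu^{\frac d2}+\sum_{w<\mu}\Omega(w)^{\frac12}\Big)^2.
\end{equation}
The terms with $w\le\mu^2$ sum to $O(\mu^{2+\kappa})$. For $\mu^2\le w\le\mu$, we have $\Omega(w)=\mu^{2d-4}w^{4+\kappa-d}$. If $\kappa\ne d-4$, this is a geometric progression, which contributes $O(\mu^{2+\kappa}+\mu^{(d+\kappa)/2})$. If $\kappa=d-4$, it contributes $O(\mu^{(d+\kappa)/2}\log\frac2\mu)$. This is $O(\mu^{d/2})$ unless $\kappa=0$ and $d=4$. Thus \eqref{collect} gives
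$$\|T_{\lambda,z}\|\ls\lambda^{-\frac d2}+\lambda^{-2-\kappa},$$
with an additional factor $\log^2(2\lambda)$ in the exceptional case. Since $\kappa>0$ in the smooth case, this proves (1) and (2).

For (3), no decomposition is needed. By \eqref{minors}, $|\partial^\gamma h|\ls\mu^{-|\gamma|}\Lambda_\mu$ for all $\gamma$. We apply Lemma \ref{Lem:Schur} to $a=h^k\psi$ with $w_1=w_2=\mu$ and $W=C\Lambda_\mu^k\ls\Lambda_\mu^{1+\nu}$, where $\nu=1$ in the smooth case. Then \eqref{levelL} gives $\|T[a]\|\ls\mu^d$. \qed

\section{Damped estimates: Lower bounds}

We prove Theorem \ref{Thm:lower}. For $b\in C_c^\infty(\R)$ and $\re s>0$, we use the classical asymptotic formulas \cite[Chapter II]{Er}: as $t\to+\infty$,
\begin{align}
\int e^{itv^2}|v|^sb(v)\,dv&=\Big(\Gamma\big(\tfrac{s+1}2\big)e^{\frac{i\pi(s+1)}4}b(0)+o(1)\Big)t^{-\frac{s+1}2},\label{asym1}\\
\int e^{-itv}|v|^sb(v)\,dv&=\Big(-2\Gamma(s+1)\sin\big(\tfrac{\pi s}2\big)b(0)+o(1)\Big)t^{-s-1}.\label{asym2}
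\end{align}
Write $P(\xi)=\omega(r)$ with $r=|\xi|$, so that $\omega(r)=\frac12-\frac18(r^2-2)^2$. Then
$$\det D^2P=\omega''(r)\Big(\frac{\omega'(r)}r\Big)^{d-1}=\Big(1-\frac32r^2\Big)\Big(1-\frac12r^2\Big)^{d-1}.$$

Let $\psi_1$ be radial, supported near the sphere $r^2=2$, and equal to $1$ on it. In polar coordinates with $v=(r^2-2)/\sqrt8$, the function $e^{it/2}\mathcal I_z(t,0)$ is the integral in \eqref{asym1}, with $s=(d-1)z$ and $b(0)\ne0$. This gives the first bound.

Let $\psi_2$ be radial, supported near the sphere $r^2=\frac23$, and equal to $1$ on it. There $\omega'\ne0$, and the determinant has a simple zero. With $v=\omega(r)-\omega(\sqrt{2/3})$, the function $\mathcal I_z(t,0)$ is a unimodular multiple of the integral in \eqref{asym2}, with $s=z$ and $b(0)\ne0$. Since $\sin(\pi z/2)\ne0$ for $z\notin2\Z$, the second bound follows.

The statement for operators is a consequence of Lemma \ref{Lem:transfer}. \qed

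\section{Application 1: Strichartz estimates for general symbols}

We prove Theorem \ref{Thm:Strichartz}. For long times we use the wave packet estimate. For short times, the determinant can be replaced by a larger regularized one, and the resulting gain closes a bootstrap argument.

We regard $s_i$ and $\Lambda_\mu$ as functions of $\xi$, formed from $D^2P(\xi)$. For a multiplier $b$, let $U_bf=b(D)e^{-itP(D)}f$. For $0<\mu\le1$, let $\mathcal C(\mu)$ be the norm of
$$U_{\psi\Lambda_\mu^\theta}:L^2\to L^q(I;L^r),$$
where $I$ is any interval of length $\mu^{-2}$. Since $|\det D^2P|\le\Lambda_\mu$, it suffices to bound $\mathcal C(\mu)$ uniformly in $\mu$. Fix $\mu_0>0$. By Bernstein's inequality,
$$\mathcal C^*=\sup_{\mu_0\le\mu\le1}\mathcal C(\mu)<\infty.$$

\subsection{Decomposition}
Let $\mu\in[\mu_0,1]$. Put $\mathcal R=(D^2P+i\mu)^{-1}$ and $\varpi=\|\mathcal R\|_{\mathrm{HS}}^{-1}$. Then
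$$\varpi\sim s_d+\mu,\qquad\Lambda_\mu=|\det\mathcal R|^{-1}\ls\varpi\ls1.$$
Differentiating the inverse matrix, we get $\|\partial^\gamma\mathcal R\|\ls\varpi^{-1-|\gamma|}$. Hence
$$|\partial^\gamma\varpi|\ls\varpi^{1-|\gamma|},\qquad|\partial^\gamma\Lambda_\mu|\ls\Lambda_\mu\varpi^{-|\gamma|}.$$
With $\chi$ as in Section 3, we write $\psi\Lambda_\mu^\theta$ as the sum of the functions
$$b=\psi\Lambda_\mu^\theta\,\chi(\Lambda_\mu/\sigma)\,\chi(\varpi/w)$$
over dyadic $\sigma$ and $w$ with $\sigma\ls w\ls1$ and $w\gs\mu$. Each piece satisfies $|\partial^\gamma b|\ls\sigma^\theta w^{-|\gamma|}$.

Let $\alpha=1-\frac2r=\frac4{dq}$. Since $\theta>\frac\alpha2$, we can choose $\nu,\epsilon>0$ with
\begin{equation}\label{choice}
2\theta>\alpha(1+\nu+4d\epsilon).
\end{equation}
Let $R=R_0\sigma^{-\epsilon}$ and $\mu'=\min\{Rw,1\}$, where $R_0$ is a large constant. In particular, $\mu'\ge\mu$.

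\subsection{Short and long times}
Suppose first that $\mu'<1$. On the support of $b$, we have $\Lambda_{\mu'}\gs R\Lambda_\mu$, by comparing the factors containing $s_d$. So $|b|\ls R^{-\theta}|\psi|\Lambda_{\mu'}^\theta$. If $\mu'=1$, we use Bernstein's inequality instead. In both cases, on every interval $I'$ of length $(\mu')^{-2}$,
\begin{equation}\label{short}
\|U_b\|_{L^2\to L^q(I';L^r)}\ls R^{-\theta}\mathcal C^*+\sigma^\theta.
\end{equation}

Next, let $(\mu')^{-2}\le|t|\le\mu^{-2}$ and $g=|t|^{-1/2}$. Since $\mu\le g\le Rw$, we have $\sigma\ls\Lambda_g$ on the support of $b$. Therefore
$$\big|\partial^\gamma|b|^2\big|\ls R^{4d}\sigma^{2\theta-1-\nu}\Lambda_g^{1+\nu}g^{-|\gamma|}\quad\text{for }|\gamma|\le4d.$$
Lemmas \ref{Lem:Schur} and \ref{Lem:transfer}, together with \eqref{levelL}, bound the kernel of $|b|^2(D)e^{-itP(D)}$ by $CR^{4d}\sigma^{2\theta-1-\nu}|t|^{-d/2}$. Interpolating with the $L^2$ bound $C\sigma^{2\theta}$, we obtain
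\begin{equation}\label{long}
\big\||b|^2(D)e^{-itP(D)}\big\|_{L^{r'}\to L^r}\ls\sigma^{2\theta}\big(R^{4d}\sigma^{-1-\nu}\big)^\alpha|t|^{-\frac2q}.
\end{equation}

\subsection{Proof of Theorem \ref{Thm:Strichartz}}
Let $F\in L^{q'}(I;L^{r'})$ with $|I|=\mu^{-2}$. Split $F=\sum_kF_k$ according to consecutive intervals of length $(\mu')^{-2}$. Then
$$\|U_b^*F\|_2^2=\sum_{k,l}\la U_b^*F_k,U_b^*F_l\ra.$$
For $|k-l|\le1$, we use \eqref{short} and $q'\le2$. For $|k-l|\ge2$, we use \eqref{long} and the Hardy--Littlewood--Sobolev inequality. This gives
$$\|U_b\|_{L^2\to L^q(I;L^r)}\ls R_0^{-\theta}\sigma^{\epsilon\theta}\mathcal C^*+R_0^{2d\alpha}\sigma^{\theta-\frac\alpha2(1+\nu+4d\epsilon)}.$$
For each $\sigma$ there are $O(1+|\log\sigma|)$ values of $w$. By \eqref{choice}, we may sum over all pieces and obtain
$$\mathcal C^*\le CR_0^{-\theta}\mathcal C^*+CR_0^{2d\alpha},$$
where $C$ is independent of $R_0$ and $\mu_0$. Taking $R_0$ large, we get a bound for $\mathcal C^*$ that is independent of $\mu_0$. \qed

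\section{Application 2: Higher-order equations without frequency cutoff}

We prove Theorem \ref{Thm:poly}. The affine part of $P$ only produces a translation and a phase factor, so we may remove it. Decompose frequency space smoothly into the ball $|\xi|\ls1$, for $k=0$, and the shells $|\xi|\sim2^k$, for $k\ge1$. The polynomials
$$P_k(\xi)=(A2^{kn})^{-1}P(2^k\xi)$$
have coefficients of modulus at most $1$, and
$$\mathcal D(2^k\xi)=|\det D^2P_k(\xi)|\Big(\frac{2^k}{\la2^k\xi\ra}\Big)^{(n-2)d}.$$
On the rescaled $k$-th region, the last factor is bounded above and below, and its derivatives are bounded, uniformly in $k$. Its powers can thus be absorbed in the cutoff $\psi$.

We apply Theorem \ref{Thm:upper}(2) to $P_k$ with $\lambda=A2^{kn}|t|$, and use the trivial bound if $\lambda\le1$. The $k$-th piece of the kernel is then at most
$$C2^{kd}(A2^{kn}|t|)^{-\frac d2}=C2^{-\frac{k(n-2)d}2}(A|t|)^{-\frac d2}.$$
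Similarly, Theorem \ref{Thm:Strichartz} bounds the $L^2\to L^q_tL^r_x$ norm of the $k$-th piece by
$$C(A2^{kn})^{-\frac1q}2^{kd(\frac12-\frac1r)}=C2^{-\frac{k(n-2)}q}A^{-\frac1q}.$$
Both bounds are summable in $k$, since $n\ge3$. \qed

\end{document}
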